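\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ku}{\Bbbk}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\toba}{{\mathfrak B}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\tq}{\widetilde q}
\newcommand{\ydg}{{}_{\ku \Gamma}^{\ku \Gamma}\mathcal{YD}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\def\pf{\begin{proof}}
\def\epf{\end{proof}}

\begin{document}

\title{A gap in the growth of pointed Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

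\begin{abstract}
Over an algebraically closed field of any characteristic, a finitely
generated pointed Hopf algebra with abelian group either grows at least
like $\exp(n^c)$ for some $c>0$, or is noetherian of polynomial growth.
The main step is that a Nichols algebra of diagonal type with infinite
root system grows at least like $\exp(n^c)$. This proves a quantitative
form of the Andruskiewitsch--Angiono--Heckenberger conjecture in all
characteristics. No classification is used.
\end{abstract}

\maketitle

\section*{Introduction}

Quantum groups can be recognized by their growth. Rosso \cite{Ro} proved
this for their nilpotent parts. Andruskiewitsch and Schneider \cite{AS}
then determined the pointed Hopf domains of finite Gelfand--Kirillov
dimension with finitely generated abelian group and positive braiding;
generic braidings were treated in \cite{AA}. It is natural to ask what
slow growth forces when nothing is assumed about zero divisors, the
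braiding or the characteristic, and how slow the growth has to be.

\medbreak
Our main result, Theorem \ref{main}, concerns an arbitrary finitely
generated pointed Hopf algebra with abelian group of group-like elements.
It says that
\begin{itemize}
\item either its growth is at least $\exp(n^c)$ for some $c>0$,
\item or it is noetherian and its growth is $n^d$ for an integer $d$.
\end{itemize}
Thus the growth hypothesis of \cite{AS} can be weakened a great deal.
Gaps of this kind were found by Smith \cite{Sm} for enveloping algebras,
and by Grigorchuk \cite{Gr} for residually-$p$ groups. For connected Hopf
algebras of finite Gelfand--Kirillov dimension in characteristic 0,
noetherianity and integrality of the dimension are due to Zhuang
\cite{Z}. See \cite{AHV} for recent work on noetherian pointed Hopf
algebras.

\medbreak
The heart of the matter is Theorem \ref{nichols}: \emph{a Nichols algebra
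of diagonal type with infinite root system grows at least like
$\exp(n^c)$.} Andruskiewitsch, Angiono and Heckenberger conjectured in
\cite{AAH1} that such an algebra has infinite Gelfand--Kirillov dimension.
In characteristic 0 they proved this in rank two and in Cartan type
\cite{AAH2}. Angiono and Garc\'\i a Iglesias \cite{AG} settled the
remaining cases in characteristic 0, by a case analysis based on
Heckenberger's classification \cite{H2}. As far as we know, the conjecture
was open in positive characteristic, and the lower bound is new in every
characteristic.

\medbreak
Our method is different from theirs. When the matrix of the braiding is
symmetric, the antipode turns traces twisted by a character $\sigma$ into
traces twisted by $\sigma^{-1}$. These traces can be estimated from a
PBW-basis, and the estimate is not symmetric in $\sigma$ unless certain
further roots exist. An infinite Weyl groupoid lets us apply this at
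every scale, doubling the number of roots each time.

\medbreak
The main theorem is a dichotomy, not a list of all the Hopf algebras
that occur. We do not obtain an exponent $c$ independent of the algebra,
and we do not treat non-abelian groups.

\medbreak
Here is the plan. Section 1 recalls PBW-bases and reflections. Section 2
contains the argument with traces, and Section 3 applies it to Nichols
algebras. In Section 4 we pass to graded braided Hopf algebras over
abelian groups. The main theorem is deduced in Section 5.

\section{Preliminaries}

\subsection*{Notation}
The field $\ku$ is algebraically closed, of any characteristic, and
$0\in\N$. We refer to \cite{M} for Hopf algebras, and to \cite{AS2, HS}
for Nichols algebras $\toba(V)$ and braided Hopf algebras. The braided
adjoint action is denoted by $\ad$, the antipode by $\Ss$, and the
augmentation ideal of $R$ by $R^+$. We put $(n)_q=1+q+\dots+q^{n-1}$, and
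we write $|\gamma|$ for the $\ell^1$-norm of $\gamma\in\Z^\theta$.

\begin{defi}
An algebra \emph{grows fast} if it has a finite-dimensional subspace
$C\ni 1$ such that, for some $c>0$, $\dim C^n\ge\exp(n^c)$ for all large
$n$.
\end{defi}

It is enough that $\dim C^{k^s}\ge 2^k$ for some $s$ and all large $k$.
If $\gr A$ grows fast for some algebra filtration, so does $A$. For a
finitely generated connected graded algebra $R$, the condition means that
$\dim R_{\le n}\ge \exp(n^c)$ for some $c>0$ and all large $n$.

\subsection*{Nichols algebras of diagonal type}
Let $V$ be a braided vector space with basis $x_1,\dots,x_\theta$ and
braiding $x_i\otimes x_j\mapsto q_{ij}\,x_j\otimes x_i$. We grade
$\toba(V)$ by $\deg x_i=\alpha_i$, the standard basis of $\Z^\theta$. Let
$\chi$ be the bicharacter with $\chi(\alpha_i,\alpha_j)=q_{ij}$, and put
$$
q(\gamma)=\chi(\gamma,\gamma),\qquad
\tq(\gamma,\delta)=\chi(\gamma,\delta)\chi(\delta,\gamma)
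=\frac{q(\gamma+\delta)}{q(\gamma)q(\delta)}.
$$
Two indices $i\ne j$ are \emph{neighbours} if
$\tq(\alpha_i,\alpha_j)\neq1$. By twisting
\cite[Prop.~2.2]{AS}, the Hilbert series of $\toba(V)$ depends only on the
function $q$. So we can make $\chi$ symmetric without changing either.

\begin{teo}[Kharchenko \cite{Kh}; see also \cite{GH}]\label{pbw}
There are a totally ordered set $L$, elements $y_u\in\toba(V)$ of degree
$\beta_u\neq0$, and heights $2\le h_u\le\infty$, $u\in L$, with the
following properties.

(a). The ordered monomials $\prod_u y_u^{e_u}$, $0\le e_u<h_u$, form a
basis.

(b). The elements $y_uy_v-\chi(\beta_u,\beta_v)y_vy_u$ for $u<v$, and
$y_u^{h_u}$ for $h_u<\infty$, are linear combinations of basis monomials
in the $y_w$ with $w>u$.

(c). If $h_u<\infty$, then $q(\beta_u)$ is a root of 1, and each prime
factor of $h_u$ divides its order or is the characteristic of $\ku$.

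(d). The first generator is $x_1$, and its height is the least $N\geq 1$
with $(N)_{q_{11}}=0$. No other $\beta_u$ is a multiple of $\alpha_1$.
\qed
\end{teo}

The \emph{exponent} of a word in the $y_u$ is the vector
$e\in\N^{(L)}$ that counts its letters. Write $e<e'$ if $e_u<e'_u$ for the
least $u$ at which they differ. This total order is compatible with
addition, and the corrections in (b) lower the exponent. Hence exponents
define an algebra filtration of $\toba(V)$, finite in each degree, with
associated graded algebra
\begin{equation}\label{grB}
A=\ku\langle y_u: u\in L\rangle\big/
\big(y_uy_v-\chi(\beta_u,\beta_v)y_vy_u\ \ (u<v),\quad y_u^{h_u}\big).
\end{equation}
We say that $V$ has a \emph{finite root system} if $L$ is finite. Then
$\toba(V)$ is finitely presented and has finite Gelfand--Kirillov
dimension.

\subsection*{Reflections}
Let $E=(e_1,\dots,e_\theta)$ be an ordered basis of $\Z^\theta$. Let
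$\toba_E$ be the Nichols algebra of the matrix $(\chi(e_i,e_j))$, graded
by $\deg x_i=e_i$. Write its Hilbert series as
$$
\prod_{0\neq\delta\in\N e_1+\dots+\N e_\theta}(1-t^\delta)^{-a_E(\delta)},
\qquad a_E(\delta)\in\Z.
$$
We extend $a_E$ to $\Z^\theta$ by $a_E(-\delta)=a_E(\delta)$, and by zero
elsewhere. Applying Theorem \ref{pbw} to $\toba_E$, we see that for
positive $\delta$
\begin{equation}\label{mult}
a_E(\delta)=\#\{u:\beta_u=\delta\}-\#\{u:h_u\beta_u=\delta\}.
\end{equation}
For $i\ne j$ let $m_{ij}\in\N\cup\{\infty\}$ be the least $r$ such that
\begin{equation}\label{mij}
(r+1)_{q(e_i)}\,\big(1-q(e_i)^r\,\tq(e_i,e_j)\big)=0 .
\end{equation}
If $m_{ij}<\infty$ for all $j\neq i$, the \emph{reflection} $s_iE$ is
obtained by replacing $e_i$ by $-e_i$ and each other $e_j$ by
$e_j+m_{ij}e_i$. A \emph{base} is an ordered basis reached from the
standard one by reflections. The following facts are due to Rosso
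\cite{Ro} and Heckenberger \cite{H1}; see \cite{HS} for proofs over
arbitrary fields.

\begin{teo}\label{refl}
(a). If $\gamma\in\sum_{i\neq j}\N e_i$, then
$a_E(e_j+\gamma)=\dim\,\ad\big((\toba_E)_\gamma\big)(x_j)$. In particular
$a_E(e_j+re_i)=1$ for $0\le r\le m_{ij}$.

(b). If $s_iE$ is defined, then $s_is_iE=E$ and $a_{s_iE}=a_E$.

(c). $V$ has a finite root system if and only if all the $m_{ij}$ of all
bases are finite and there are finitely many bases. In this case each
$\beta_u$ belongs to a base, and $h_u$ is the least $N\ge1$ with
$(N)_{q(\beta_u)}=0$. Moreover, a linear form on $\R^\theta$ that vanishes
at no $\beta_u$ is positive on all the members of some base. \qed
\end{teo}

By (b), all bases define the same function, which we denote by $a$.

\begin{lema}\label{valency}
If $V$ has a finite root system, then no index has four neighbours.
\end{lema}

\pf
Suppose that $1,2,3,4$ are neighbours of $5$. Let $\partial_j$ be the
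skew-derivation of $\toba(V)$ with $\partial_j(x_i)=\delta_{ij}$ and
$\partial_j(yz)=\partial_j(y)z+\chi(\deg y,\alpha_j)y\partial_j(z)$. Then
$$
\partial_j\big(\ad x_i(y)\big)=q_{ij}\ad x_i(\partial_jy)
+\delta_{ij}\big(1-\tq(\alpha_i,\deg y)\big)y .
$$
For distinct $i,j\le4$ it follows that
$\partial_i\partial_j(\ad x_i\ad x_j(x_5))\ne0$. Hence
$a(\alpha_5+\alpha_i+\alpha_j)\neq0$ by Theorem \ref{refl} (a).

The four vectors $\alpha_5+\alpha_i+\alpha_j$ with $i\in\{1,2\}$ and
$j\in\{3,4\}$ span a space $W$ of dimension 3. They generate
$W\cap\R_{\ge0}^\theta$, which is a cone over a square.

Choose a linear form $\ell$ that vanishes on $W$ and at no
$\beta_u\notin W$. Add to it a small positive multiple of the sum of the
coordinates, and take a base $E$ on which the result is positive. Then
$\ell\ge0$ on $E$. The members of $E$ killed by $\ell$ lie in
$W\cap\R_{\ge0}^\theta$, and each of our four vectors is a nonnegative
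combination of them. So the cone over the square is generated by linearly
independent vectors, which is absurd.
\epf

\section{Twisted traces}

Throughout this section $\chi$ is symmetric. Let $\sigma$ be a character
of $\Z^\theta$. For a $\Z^\theta$-graded algebra $B$, let $C^\sigma(B)$ be
the twisted Hochschild complex. Its $n$-th term is $B^{\otimes(n+1)}$, and
its differential is
\begin{align*}
z_0\otimes\dots\otimes z_n\mapsto
&\sum_{i<n}(-1)^i z_0\otimes\dots\otimes z_iz_{i+1}\otimes\dots\otimes z_n\\
&+(-1)^n\sigma(\deg z_n)^{-1}\,z_nz_0\otimes z_1\otimes\dots\otimes z_{n-1}.
\end{align*}
Thus $H_0C^\sigma(B)$ is the quotient of $B$ by the span of the elements
$yz-\sigma(\deg z)^{-1}zy$. Its dual is the space of $\sigma$-twisted
traces.

\begin{lema}\label{symmetry}
$H_0C^\sigma(\toba(V))\simeq H_0C^{\sigma^{-1}}(\toba(V))$ as graded
vector spaces.
\end{lema}

\pf
The antipode is bijective and
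$\Ss(yz)=\chi(\deg y,\deg z)\Ss(z)\Ss(y)$. Since $\chi$ is symmetric,
$\Ss$ maps $yz-\sigma(\deg z)^{-1}zy$ to a non-zero multiple of
$\Ss(y)\Ss(z)-\sigma(\deg z)\Ss(z)\Ss(y)$.
\epf

The filtration by exponents induces a filtration of $C^\sigma(\toba(V))$.
Its graded pieces are the components $C^\sigma(A)_e$ of total exponent
$e$, where $A$ is the algebra \eqref{grB}. We compute their homology as
Bergh and Oppermann \cite{BO} do for twisted tensor products.

\begin{lema}\label{pieces}
Fix an exponent $e$. For each $u$ with $e_u>0$ put
$$
\tau_u=\sigma(\beta_u)\prod_{v<u}\chi(\beta_v,\beta_u)^{e_v}
\prod_{v>u}\chi(\beta_u,\beta_v)^{-e_v}.
$$

(a). Assume that $H_0$ or $H_1$ of $C^\sigma(A)_e$ is non-zero. Then for
each such $u$, either $\tau_u=1$ and $e_u\le h_u$, or $e_u=h_u<\infty$ and
$\tau_u^{h_u}=1$.

(b). If $\tau_u=1$ and $e_u<h_u$ for each such $u$, then
$H_0C^\sigma(A)_e\neq0$.
\end{lema}

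\pf
Let $\omega$ be the bicharacter of $\Z^{(L)}$ with
$\omega(u,v)=\chi(\beta_u,\beta_v)$ for $u<v$, and $\omega(u,v)=1$
otherwise. Then $A$ is the twist by $\omega$ of the commutative algebra
$A'=\bigotimes_u\ku[y_u]/(y_u^{h_u})$. Multiply each tensor of monomials
$z_0\otimes\dots\otimes z_n$ by $\prod_{i<j}\omega(z_i,z_j)$, evaluating
$\omega$ on exponents. This identifies $C^\sigma(A)_e$ with the component
of exponent $e$ of the Hochschild complex of $A'$, twisted by the
character
$$
z\mapsto\sigma(\deg z)\,\omega(e,z)/\omega(z,e).
$$
This character sends $y_u$ to $\tau_u$. By the K\"unneth formula, it
remains to consider $D=\ku[y]/(y^h)$, twisted by a scalar $\tau$, in a
degree $e>0$.

The usual periodic resolution gives the complex
$$
D\xleftarrow{\ (1-\tau^{-1})y\ }D
\xleftarrow{\ (h)_{\tau^{-1}}\,y^{h-1}\ }D\longleftarrow\cdots,
$$
whose first terms have generators in degrees $0$, $1$, $h$. If $h=\infty$,
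only the first two terms occur. If $\tau=1$, then $H_0$ is non-zero
exactly in the degrees $e<h$, and $H_1$ vanishes in the degrees $e>h$. If
$\tau\ne1$, then $H_0$ vanishes in positive degrees, and $H_1$ can be
non-zero only if $e=h$ and $\tau^h=1$.
\epf

The next proposition is the key to the paper. Its conclusion resembles
the axiom for isotropic roots in Serganova's generalized root systems
\cite{Se}.

\begin{prop}\label{key}
Assume that $\ku$ has characteristic $p>0$, and that $\chi^M=1$ for some
multiple $M\geq 1$ of $p$. Let $\alpha$ belong to a base, and let $N\geq1$
be minimal with $(N)_{q(\alpha)}=0$. Let $\gamma\in\Z^\theta$ satisfy
\begin{itemize}
\item $a(\gamma)\ne0$ and $\tq(\alpha,\gamma)\neq1$;
\item $\alpha,\gamma$ are part of a basis of $(\Z/M)^\theta$.
\end{itemize}
Then there is an integer $k$ with $0<|k|\le N$ such that
$$
a(\gamma+k\alpha)\neq0\qquad\text{and}\qquad
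\tq(\alpha,\gamma+k\alpha)\neq1 .
$$
\end{prop}

\pf
By Theorem \ref{refl} (b), we may assume that the base is the standard
one and that $\alpha=\alpha_1$. Changing its sign if necessary, we may
assume that $\gamma\in\N^\theta$. We may also extend $\ku$, and so take it
of infinite transcendence degree. Assume that no such $k$ exists.

No vector $\gamma+k\alpha$ is divisible by a prime factor of $M$. By
\eqref{mult} and Theorem \ref{pbw} (c), $a(\gamma+k\alpha)$ is therefore
the number of $u$ with $\beta_u=\gamma+k\alpha$.

\medbreak
{\it Step I. The degree.}
Put $j=1$ if $\tq(\alpha,\gamma+\alpha)\ne1$, and $j=2$ otherwise. In the
second case $q(\alpha)^2=\tq(\alpha,\gamma)^{-1}\neq1$. Then $N\ge3$ and
$\tq(\alpha,\gamma+2\alpha)=q(\alpha)^2\neq1$. Since $q(\alpha)^N=1$, in
both cases the vector $\eta=\gamma+j\alpha$ satisfies
\begin{equation}\label{eta}
0<j<N,\qquad \tq(\alpha,\eta)=\tq(\alpha,\eta-N\alpha)\neq1 .
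\end{equation}
We shall work in degree $\eta$, where only finitely many exponents occur.

\medbreak
{\it Step II. The character.}
Let $\Lambda=\Z\alpha+\Z\gamma$. The torsion subgroup of
$\Z^\theta/\Lambda$ is cyclic, because $\alpha$ is primitive. Its order is
prime to $M$, hence to $p$. So there is an injective character $\sigma_1$
of $\Z^\theta/\Lambda$.

Put $s=\chi(\alpha,\gamma)$, so that $s^2=\tq(\alpha,\gamma)\neq1$. Since
$\alpha,\eta$ are part of a basis modulo $M$, there is a character
$\sigma_2$ of $\Z^\theta$ with $\sigma_2^M=1$, $\sigma_2(\alpha)=s$ and
$\sigma_2(\eta)=1$. Let $\sigma=\sigma_1\sigma_2$. Then
$\sigma(\alpha)=s$, $\sigma(\eta)=1$, and
\begin{equation}\label{isolate}
\sigma(\delta)^{M^r}=1\text{ for some }r\quad\Longrightarrow\quad
\delta\in\Lambda .
\end{equation}

\medbreak
{\it Step III. The graded pieces.}
Let $\rho\in\{\sigma,\sigma^{-1}\}$. Let $e$ be an exponent of degree
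$\eta$ such that $H_0$ or $H_1$ of $C^\rho(A)_e$ is non-zero. By Lemma
\ref{pieces} (a), Theorem \ref{pbw} (c) and \eqref{isolate}, we have
$\beta_u\in\Lambda$ whenever $e_u>0$.

An element $k\alpha+l\gamma$ of $\N^\theta$ has $l\ge0$, and $x_1$ is the
only generator with $l=0$. Since $\eta$ has $l=1$, it follows that $e$ is
the exponent of a word $x_1^{\,i}y_v$ with
$$
\beta_v=\eta-i\alpha=\gamma+(j-i)\alpha .
$$
By Lemma \ref{pieces} (a), $0\le i\le N$. If $i\neq j$, our assumption
gives $\tq(\alpha,\beta_v)=1$. By \eqref{eta}, this excludes $i=0$ and
$i=N$. Thus $0<i<N$ in all cases, and the scalar $\tau$ attached to $x_1$
must be 1. As $x_1$ is the first generator, this means
$$
\rho(\alpha)=\chi(\alpha,\beta_v).
$$
The right-hand side is $s$ if $i=j$, and has square 1 if $i\neq j$.

\medbreak
{\it Step IV. Conclusion.}
For $\rho=\sigma^{-1}$ we have $\rho(\alpha)=s^{-1}$, so neither case is
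possible. All graded pieces have $H_0=0$, and therefore
$H_0C^{\sigma^{-1}}(\toba(V))_\eta=0$.

For $\rho=\sigma$, only the exponents of $x_1^{\,j}y_v$ with
$\beta_v=\gamma$ are possible. There is at least one such $v$, because
$a(\gamma)\ne0$. For these exponents the scalar attached to $x_1$ is 1,
and $\tau_v=\sigma(\gamma)s^j=\sigma(\eta)=1$. So they have $H_0\ne0$ by
Lemma \ref{pieces} (b).

Let $e$ be the largest of them. Let $F$ be the subcomplex of
$C=C^\sigma(\toba(V))_\eta$ of filtration at most $e$. Then $H_0F\neq0$,
since it maps onto $H_0C^\sigma(A)_e$. Also $H_1(C/F)=0$, since this holds
for each graded piece of $C/F$. Hence $H_0C\ne0$. This contradicts Lemma
\ref{symmetry}.
\epf

\section{Growth of Nichols algebras of diagonal type}

Call two bases $E$, $E'$ \emph{similar} if the linear map $T$ with
$TE=E'$ preserves the function $q$. Then $T$ commutes with the
reflections, so it permutes the bases. The maps $T$ that arise in this way
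form a subgroup $\mathcal G$ of $GL_\theta(\Z)$.

\begin{lema}\label{T}
Assume that all the $m_{ij}$ of all bases are finite, and that there are
infinitely many bases. Then $\mathcal G$ contains an element of infinite
order.
\end{lema}

\pf
The kernel of $GL_\theta(\Z)\to GL_\theta(\Z/3)$ is torsion-free. So it is
enough to show that $\mathcal G$ is infinite.

Let $\Omega$ be the set of members $e$ of bases such that $q(e)$ is not a
root of 1. If $e_i\in E\cap\Omega$, then
$\tq(e_i,e_j)=q(e_i)^{-m_{ij}}$ for all $j\ne i$, and it follows that
$s_iE$ is similar to $E$. The corresponding element of $\mathcal G$ is a
linear reflection with $(-1)$-eigenspace $\R e_i$. So we are done if
$\Omega$ is infinite.

Let $\Omega$ be finite. The group generated by the $q_{ij}$ contains only
finitely many roots of 1. Hence $q$ takes finitely many values on the
members of bases. We claim that the same holds for $\tq(e_i,e_j)$, where
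$e_i\ne e_j$ lie in a common base. This is clear when both are in
$\Omega$. Otherwise we may assume that $q(e_i)$ is a root of 1 and that
$\tq(e_i,e_j)\ne1$. Then $m=m_{ij}$ is positive. It is bounded by the
order of $q(e_i)$ if $q(e_i)\neq1$, and by the characteristic if
$q(e_i)=1$. Now
$$
\tq(e_i,e_j)^m=q(e_j+me_i)\,q(e_j)^{-1}q(e_i)^{-m^2},
$$
and $e_j+me_i$ belongs to a base. The claim follows. So there are only
finitely many similarity classes of bases, and $\mathcal G$ is infinite.
\epf

\begin{teo}\label{nichols}
For a finite-dimensional braided vector space $V$ of diagonal type, the
following conditions are equivalent.

(a). $V$ has a finite root system.

(b). $\toba(V)$ has finite Gelfand--Kirillov dimension.

(c). $\toba(V)$ does not grow fast.
\end{teo}

\pf
Clearly (a) $\implies$ (b) $\implies$ (c). Assume that the root system is
infinite. We show that $\toba(V)$ grows fast.

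\medbreak
{\it Step I. A sufficient condition.}
It is enough to find $c>0$ such that
\begin{equation}\label{count}
\#\{\delta:\ a(\delta)\ne0,\ |\delta|\le n\}\ge n^c
\qquad\text{for all large }n.
\end{equation}
Indeed, by \eqref{mult} there are then at least $n^c/4$ generators $y_u$
of degree at most $n$. Any $k$ of them give $2^k$ basis monomials of
degree at most $kn$.

If some $m_{ij}$ of some base is infinite, \eqref{count} follows from
Theorem \ref{refl} (a). So by Theorem \ref{refl} (c) and Lemma \ref{T}, we
may assume that there is $T\in\mathcal G$ of infinite order. Let $E$ be
the standard base.

\medbreak
{\it Step II. Reduction to a finite field.}
Choose a finite sequence of reflections leading from $E$ to $TE$. For the
bases along this sequence, consider the left-hand sides of \eqref{mij}
with $r<m_{ij}$. These are finitely many non-zero elements of the subring
of $\ku$ generated by the $q_{ij}^{\pm1}$. This ring is a finitely
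generated domain, so it has a maximal ideal that contains none of them.
The residue field is finite.

For the reduced matrix, the same sequence of reflections leads from $E$ to
$TE$, and $T$ still preserves $q$. The dimensions of the homogeneous
components of $\toba(V)$ are ranks of quantum symmetrizers, so they do not
increase under reduction. Hence it suffices to treat the reduced matrix.

We may therefore assume that $\ku$ has characteristic $p>0$ and that the
$q_{ij}$ are roots of 1. After twisting, $\chi$ is symmetric. Choose a
multiple $M$ of $p$ with $\chi^M=1$. Replacing $T$ by a power, we may
assume that $T\equiv\id\pmod M$.

\medbreak
{\it Step III. Doubling.}
Since $T$ has infinite order, the sequence $(T^r\alpha)_{r\ge0}$ is
unbounded for some $\alpha=\alpha_i$. The index $i$ has a neighbour $j$,
for otherwise the $i$-th member of every base would be $\pm\alpha$. Let
$N\geq 1$ be minimal with $(N)_{q(\alpha)}=0$. Put
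$$
X=\{\gamma\in\alpha_j+\Z\alpha+M\Z^\theta:\
a(\gamma)\ne0,\ \tq(\alpha,\gamma)\ne1\}.
$$
Then $\alpha_j\in X$. Each $T^r\alpha$ belongs to a base and is congruent
to $\alpha$ modulo $M$. So Proposition \ref{key} shows:
\begin{equation}\label{move}
\text{for }\gamma\in X\text{ and }r\ge0,\quad
\gamma+kT^r\alpha\in X\quad\text{for some }0<|k|\le N.
\end{equation}

Let $\|T\|$ be the operator norm of $T$. Choose vectors
$\delta_0=\alpha,\delta_1,\delta_2,\dots$ among the $T^r\alpha$ such that
$$
5N|\delta_{l-1}|\le|\delta_l|\le5N\|T\|\,|\delta_{l-1}| .
$$
For this, take as $\delta_l$ the first term after $\delta_{l-1}$ that
satisfies the left inequality.

Put $X_0=\{\alpha_j\}$. Given $X_{l-1}\subset X$, use \eqref{move} to
choose for each $\gamma\in X_{l-1}$ an element
$\gamma+k_\gamma\delta_l\in X$ with $0<|k_\gamma|\le N$. Let $X_l$ consist
of $X_{l-1}$ and these elements. By induction, the elements of $X_l$ have
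norm at most $2N|\delta_l|$. So the diameter of $X_{l-1}$ is less than
$|\delta_l|$. Hence the new elements are distinct, and none of them lies
in $X_{l-1}$.

Thus $X_l$ consists of $2^l$ vectors of norm at most $2N(5N\|T\|)^l$. This
proves \eqref{count}.
\epf

Together with Theorem \ref{refl} (c), this has the following consequence.

\begin{cor}
In positive characteristic, the Nichols algebra of a matrix of roots of 1
is either finite-dimensional or grows fast. \qed
\end{cor}

\section{Graded braided Hopf algebras over abelian groups}

Let $\Gamma$ be an abelian group. In this section $R$ is a connected
$\N$-graded Hopf algebra in $\ydg$. The first lemma replaces the
PBW-theorem in the argument of \cite{Sm}.

\begin{lema}\label{products}
Let $w_1,\dots,w_k\in R^+$ be homogeneous for the $\Gamma$-grading. Assume
that they are linearly independent modulo $(R^+)^2$, or that they are
primitive and linearly independent. Then the $2^k$ products
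$w_{j_1}\cdots w_{j_r}$, $j_1<\dots<j_r$, are linearly independent.
\end{lema}

\pf
In the first case, filter $R$ by the powers of $R^+$. The associated
graded Hopf algebra maps onto $\toba(R^+/(R^+)^2)$. In the second case use
the coradical filtration. The associated graded Hopf algebra contains the
Nichols algebra of the space of primitive elements. So we may assume that
$R=\toba(W)$ and that the $w_j$ lie in $W$.

Take a linear form $f$ on $W$ with $f(w_k)=1$ and $f(w_j)=0$ for $j<k$.
Extend it by zero to the other degrees, and put
$\partial=(\id\otimes f)\Delta$. If $y$ is a word in $w_1,\dots,w_{k-1}$,
then $\partial(y)=0$ and $\partial(yw_k)=y$. The claim follows by
induction on $k$.
\epf

\begin{teo}\label{graded}
Assume that $R$ is finitely generated and does not grow fast. Then $R$ is
left and right noetherian, and $\dim R_{\le n}\asymp n^e$ for some
$e\in\N$.
\end{teo}

\pf
We shall repeatedly replace $R$ by $\gr R$, for filtrations by graded
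subspaces that are finite in each degree. This preserves the Hilbert
series, and $R$ is noetherian if $\gr R$ is. Degenerations of this kind
are a standard tool; see for instance \cite{Me}.

We say that $R$ is a \emph{pre-Nichols algebra of} $V$ if $V$ is a graded
subobject consisting of primitive elements and $V\simeq R^+/(R^+)^2$. Then
there is a Hopf surjection $R\to\toba(V)$ \cite[Prop.~2.2]{AS2}. The
elements of $V$ may have any positive degrees.

\medbreak
{\it Step I. Reduction to diagonal type.}
Filtering by the powers of $R^+$, we may assume that $R$ is generated by a
finite-dimensional space $W$ of primitive elements, and is also graded by
word length in $W$. Since $\Gamma$ is abelian, $W$ has a homogeneous basis
$w_1,\dots,w_\theta$ such that $\Gamma w_i\subset\sum_{j\le i}\ku w_j$.
Assign the number $i$ to $w_i$, and filter $R$ by the sum of these numbers
in a word. This is a Hopf filtration in $\ydg$.

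We obtain a pre-Nichols algebra $R^{(0)}$ of a module $V^{(0)}$. The
latter has a basis of \emph{weight vectors}
$x_i\in V^{\chi_i}_{g_i}$, where $g_i\in\Gamma$ and $\chi_i$ is a character
of $\Gamma$.

\medbreak
{\it Step II. Turning relations into generators.}
Suppose that $R^{(m)}$ is a pre-Nichols algebra of $V^{(m)}$, different
from $\toba(V^{(m)})$. Choose a weight vector $u\neq0$ of least degree in
the kernel of $R^{(m)}\to\toba(V^{(m)})$. It is primitive. Filter
$R^{(m)}$ by the powers of the Hopf ideal generated by $u$. The associated
graded Hopf algebra $R^{(m+1)}$ is a pre-Nichols algebra of
$V^{(m+1)}=V^{(m)}\oplus\ku u$. If $R^{(m)}=\toba(V^{(m)})$, we continue
with the constant sequence.

At each step the kernel loses one dimension in the degree of $u$, and it
remains zero in lower degrees. Let $U=\bigcup_mV^{(m)}$. It follows that
\begin{equation}\label{same}
R^{(m)}\simeq\toba(U)\quad\text{as graded Yetter--Drinfeld modules, for all }m.
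\end{equation}
In particular $\toba(V^{(m)})$ does not grow fast. By Theorem
\ref{nichols}, every $V^{(m)}$ has a finite root system.

\medbreak
{\it Step III. Transparent weights.}
Call a weight $(g,\psi)$ \emph{transparent} if $\psi(g_i)\chi_i(g)=1$ for
$1\le i\le\theta$. All the weights that occur are products of the
$(g_i,\chi_i)$. So the double braiding of a vector of transparent weight
with any other vector is trivial. Also, the product of a transparent
weight and a non-transparent weight is not transparent.

A non-transparent basis vector of $U$ outside $V^{(0)}$ is a neighbour of
some $x_i$. By Lemma \ref{valency}, there are only finitely many of them.
Choose $m$ such that $V^{(m)}$ contains them all, and replace $R$ by
$R^{(m)}$. Write $V^{(m)}=V'\oplus V''$ and $U=V'\oplus U''$, where $V'$ is
spanned by the non-transparent basis vectors, and $V''$, $U''$ by the
transparent ones. Let $\pi:R\to\toba(V')$ be the Hopf surjection that
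kills $V''$, and put
$$
K=\{y\in R:(\id\otimes\pi)\Delta(y)=y\otimes1\},\qquad I=\ker\pi .
$$
Then $K$ is an $\ad$-stable left coideal subalgebra containing $V''$. By
the usual theory of Hopf modules \cite{HS}, $R\simeq K\otimes\toba(V')$ as
left $K$-modules and as graded Yetter--Drinfeld modules, and $I=K^+R$.

We have $\toba(U)\simeq\toba(U'')\otimes\toba(V')$ by
\cite[Lemma~1.4]{AS}. Comparing graded characters in \eqref{same}, we see
that $K$ has the same weights as $\toba(U'')$. So \emph{all the weights of
$K$ are transparent}.

\medbreak
{\it Step IV. $K$ is a finitely generated Hopf subalgebra.}
Since $\ad V'(K)\subset K$ has only non-transparent weights,
\begin{equation}\label{commute}
\ad V'(K)=0 .
\end{equation}
For the same reason, the coaction
$(\pi\otimes\id)\Delta:K\to\toba(V')\otimes K$ has no component in
$V'\otimes K$. The iterated coproduct embeds $\toba^n(V')$ in
$V'^{\otimes n}$, so the coaction is trivial. Thus $K$ is contained in the
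algebra of left coinvariants, which is the right coideal $\Ss(K)$. The two
have the same Hilbert series, so they are equal. Hence $K$ is a Hopf
subalgebra.

The algebra $\toba(V')$ is finitely presented, so $I/(R^+I+IR^+)$ is
finite-dimensional. By \eqref{commute} and $V''\subset K^+$,
$$
R^+I=(V'+V'')K^+R\subset K^+R^+=IR^+ .
$$
Since $R$ is free over $K$, we have $K^+R/K^+R^+\simeq K^+/(K^+)^2$. So
this space is finite-dimensional, and $K$ is finitely generated.

\medbreak
{\it Step V. Conclusion.}
Let $\widetilde K$ be the graded Hopf algebra associated with the powers
of $K^+$. It is generated by a finite-dimensional space $Y$ of primitive
elements, and its braiding is symmetric. Hence
$\g=\ad\widetilde K(Y)$ consists of primitive elements and is closed under
braided commutators. It is spanned by the iterated commutators of elements
of $Y$.

Suppose that $\dim\g=\infty$. Then for each $j\ge1$ there is a non-zero
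commutator of length $j$ that is a weight vector. By Lemma \ref{products},
the first $k$ of them give $2^k$ linearly independent elements of length
at most $k^2$. So $\widetilde K$, and hence $R$, grows fast. This is a
contradiction. Therefore $\dim\g<\infty$.

Filter $\widetilde K$ by the number of factors from $\g$. The associated
graded algebra is generated by finitely many elements that commute up to
non-zero scalars. By \eqref{grB}, $\toba(V')$ also has a filtration with
this property. We have $I^n=(K^+)^nR$. By \eqref{commute}, the graded
algebra $\bigoplus_nI^n/I^{n+1}$ is a quotient of the braided tensor
product of $\widetilde K$ and $\toba(V')$.

So after finitely many filtrations, $R$ becomes a graded quotient of a
quantum polynomial ring in finitely many variables of positive degree.
Such an algebra is noetherian. It has the Hilbert series of a commutative
monomial algebra, so $\dim R_{\le n}\asymp n^e$ for some $e\in\N$.
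\epf

\section{Pointed Hopf algebras with abelian group}

\begin{teo}\label{main}
Let $H$ be a pointed Hopf algebra over an algebraically closed field. Assume
that $H$ is finitely generated as an algebra and that $\Gamma=G(H)$ is
abelian. Let $C\ni1$ be a finite-dimensional generating subspace. Then
exactly one of the following holds.

(a). There is $c>0$ such that $\dim C^n\ge\exp(n^c)$ for all large $n$.

(b). $H$ is left and right noetherian, and $\dim C^n\asymp n^d$ for some
$d\in\N$.
\end{teo}

\pf
The two conditions exclude each other and do not depend on $C$. So we may
take $C$ to be a subcoalgebra. Assume that (a) fails.

The coalgebra $C^n$ is an image of $C^{\otimes n}$. Hence its group-like
elements are products of $n$ group-like elements of $C$
\cite[5.3.5]{M}. In particular $\Gamma$ is finitely generated, say of rank
$s$. Let $\Gamma_n$ be the ball of radius $n$ for the generating set
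$G(C)$, so that $|\Gamma_n|\asymp n^s$.

\medbreak
{\it Step I. A filtration.}
Let $C_0\subset\dots\subset C_b=C$ be the coradical filtration of $C$. Put
$$
F_n=\sum_{j_1+\dots+j_r\le n}
\ku\Gamma\,C_{j_1}\,\ku\Gamma\cdots\ku\Gamma\,C_{j_r}\,\ku\Gamma .
$$
This is an exhaustive bialgebra filtration with $F_0=\ku\Gamma$. Hence
$\gr H\simeq R\#\ku\Gamma$, where $R$ is a connected graded Hopf algebra
in $\ydg$. By construction $\gr H$ is finitely generated, and it does not
grow fast. The algebra $R$ is generated by the $\Gamma$-translates of a
finite set $Z\subset R^+$ of homogeneous elements.

\medbreak
{\it Step II. $R$ is finitely generated.}
Suppose that $R^+/(R^+)^2$ is infinite-dimensional. Then the span of the
image of $\Gamma_j\cdot Z$ in it increases strictly with $j$. So there are
$w_j\in\Gamma_j\cdot Z$, $j\ge1$, that are linearly independent modulo
$(R^+)^2$. They are homogeneous for the $\Gamma$-grading, and $w_j$ is a
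word of length at most $2j+1$ in $Z\cup\Gamma_1$. By Lemma
\ref{products}, $\gr H$ grows fast, a contradiction.

So Theorem \ref{graded} applies: $R$ is noetherian and
$\dim R_{\le n}\asymp n^e$. The skew group algebra $R\#\ku\Gamma$ is then
noetherian, and so is $H$.

\medbreak
{\it Step III. The growth of $H$.}
The argument here follows \cite{Z}. The space
$R_{\le n}\#\ku\Gamma_n$ is spanned by words of length $O(n)$ in
generators of $\gr H$. Hence $\dim C^n$ is at least a positive constant
times $n^{e+s}$.

Conversely, $C^n\subset F_{bn}$. For the induced filtration, $D=\gr C^n$
is a graded subcoalgebra of $R\#\ku\Gamma$, and
$D_0\subset\ku\Gamma_n$. Apply the coproduct and project the second factor
to degree 0. This map sends $y\#g$ to $(y\#g)\otimes g$, and it sends $D$
into $D\otimes D_0$. Therefore $D\subset R_{\le bn}\#\ku\Gamma_n$, and
$\dim C^n=O(n^{e+s})$. So (b) holds with $d=e+s$.
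\epf

Combining this with \cite[Theorem~5.2]{AS}, we recover the
characterization of quantum groups under a weaker hypothesis.

\begin{cor}
Let $H$ be a finitely generated complex pointed Hopf domain with abelian
group and positive infinitesimal braiding. If $H$ does not grow fast, then
$H$ is one of the Hopf algebras $U(\mathcal D)$ of \cite{AS}, for a
positive datum $\mathcal D$ of finite Cartan type. \qed
\end{cor}

\begin{obs}
(i). The positive part of a quantum affine algebra has growth
$\exp(\sqrt n)$. So one cannot always have $c>1/2$ in Theorems
\ref{nichols} and \ref{main}. We do not know whether every $c<1/2$ works.
The exponent given by our proof depends on the element $T$ of Lemma
\ref{T}.

(ii). By Theorem \ref{nichols}, the tables of finite root systems in
positive characteristic, such as \cite{HW} in rank two, also classify the
Nichols algebras of diagonal type of finite Gelfand--Kirillov dimension.

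(iii). An extension of Theorem \ref{main} to all groups would include
group algebras. It would therefore contain a form of Grigorchuk's gap
problem for finitely generated groups.
\end{obs}

\begin{thebibliography}{AAH2}

\bibitem[AA]{AA} N. Andruskiewitsch and I. Angiono,
\emph{On Nichols algebras with generic braiding}, in: Modules and
comodules, Birkh\"auser (2008), 47--64.

\bibitem[AAH1]{AAH1} N. Andruskiewitsch, I. Angiono and I. Heckenberger,
\emph{On finite GK-dimensional Nichols algebras over abelian groups},
Mem. Amer. Math. Soc. \textbf{271} (2021), no. 1329.

\bibitem[AAH2]{AAH2} N. Andruskiewitsch, I. Angiono and I. Heckenberger,
\emph{On finite GK-dimensional Nichols algebras of diagonal type},
Contemp. Math. \textbf{728} (2019), 1--23.

\bibitem[AHV]{AHV} N. Andruskiewitsch, I. Heckenberger and L. Vendramin,
\emph{On Noetherian pointed Hopf algebras}, arXiv:2608.15856.

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider,
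\emph{A characterization of quantum groups},
J. Reine Angew. Math. \textbf{577} (2004), 81--104.

\bibitem[AS2]{AS2} N. Andruskiewitsch and H.-J. Schneider,
\emph{Pointed Hopf algebras}, in: New directions in Hopf algebras,
MSRI Publ. \textbf{43} (2002), 1--68.

\bibitem[AG]{AG} I. Angiono and A. Garc\'\i a Iglesias,
\emph{Finite GK-dimensional Nichols algebras of diagonal type and finite
root systems}, arXiv:2212.08169.

\bibitem[BO]{BO} P. A. Bergh and S. Oppermann,
\emph{Cohomology of twisted tensor products},
J. Algebra \textbf{320} (2008), 3327--3338.

\bibitem[GH]{GH} M. Gra\~na and I. Heckenberger,
\emph{On a factorization of graded Hopf algebras using Lyndon words},
J. Algebra \textbf{314} (2007), 324--343.

\bibitem[Gr]{Gr} R. I. Grigorchuk,
\emph{On the Hilbert--Poincar\'e series of graded algebras associated with
groups}, Mat. Sb. \textbf{180} (1989), 207--225.

\bibitem[H1]{H1} I. Heckenberger,
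\emph{The Weyl groupoid of a Nichols algebra of diagonal type},
Invent. Math. \textbf{164} (2006), 175--188.

\bibitem[H2]{H2} I. Heckenberger,
\emph{Classification of arithmetic root systems},
Adv. Math. \textbf{220} (2009), 59--124.

\bibitem[HS]{HS} I. Heckenberger and H.-J. Schneider,
\emph{Hopf algebras and root systems},
Math. Surveys Monogr. \textbf{247}, Amer. Math. Soc. (2020).

\bibitem[HW]{HW} I. Heckenberger and J. Wang,
\emph{Rank 2 Nichols algebras of diagonal type over fields of positive
characteristic}, SIGMA \textbf{11} (2015), paper 011.

\bibitem[Kh]{Kh} V. K. Kharchenko,
\emph{A quantum analog of the Poincar\'e--Birkhoff--Witt theorem},
Algebra and Logic \textbf{38} (1999), 259--276.

\bibitem[Me]{Me} E. Meir,
\emph{Geometric perspective on Nichols algebras}, arXiv:1907.11490.

\bibitem[M]{M} S. Montgomery,
\emph{Hopf algebras and their actions on rings},
CBMS Regional Conf. Ser. \textbf{82}, Amer. Math. Soc. (1993).

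\bibitem[Ro]{Ro} M. Rosso,
\emph{Quantum groups and quantum shuffles},
Invent. Math. \textbf{133} (1998), 399--416.

\bibitem[Se]{Se} V. Serganova,
\emph{On generalizations of root systems},
Comm. Algebra \textbf{24} (1996), 4281--4299.

\bibitem[Sm]{Sm} M. K. Smith,
\emph{Universal enveloping algebras with subexponential but not
polynomially bounded growth},
Proc. Amer. Math. Soc. \textbf{60} (1976), 22--24.

\bibitem[Z]{Z} G. Zhuang,
\emph{Properties of pointed and connected Hopf algebras of finite
Gelfand--Kirillov dimension},
J. London Math. Soc. \textbf{87} (2013), 877--898.

\end{thebibliography}

\end{document}
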